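\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathcal P}}
\def\F{{\mathcal F}}

\begin{document}

\title[Lossless $l^p$ decouplings]{Lossless $l^p$ decouplings for hypersurfaces with nonzero Gaussian curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the $\delta^{-\epsilon}$ loss from the Bourgain--Demeter decoupling for $C^2$ hypersurfaces with nonzero Gaussian curvature, in all dimensions and for all $p$ above the critical index. For smooth elliptic hypersurfaces we also prove a lossless weak type inequality at the critical index. This determines the order of the $l^p$ decoupling constant of the elliptic paraboloid for every $p\ge2$.
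\end{abstract}
\maketitle

\section{Statements of results}

Throughout, $n\ge 2$ and $S\subset\R^n$ is a connected compact $C^2$ hypersurface whose Gaussian curvature does not vanish. We write $k$ for the smaller of the numbers of its positive and negative principal curvatures, and call $S$ elliptic if $k=0$. The models are the paraboloids
$$H_\upsilon=\Big\{\Big(\xi,\sum_i\upsilon_i\xi_i^2\Big):\xi\in[0,1]^{n-1}\Big\},\qquad \upsilon\in\{-1,1\}^{n-1}.$$

For $0<\delta\le\frac12$, cover the $\delta$ neighborhood of $S$ with a boundedly overlapping collection $\P_\delta$ of tangent boxes of dimensions $\sim\delta^{1/2}\times\dots\times\delta^{1/2}\times\delta$. In this section $f=\sum_{\theta\in\P_\delta}f_\theta$, where $\widehat{f_\theta}$ is supported in $\theta$. Implicit constants may depend on $S$ and $p$, but never on $\delta$ or $f$. The critical index is $p_c=\frac{2(n+1)}{n-1}$.

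Bourgain and Demeter \cite{BD2,BD3} proved that
\begin{equation}\label{bdp}
\|f\|_p\lesssim_\epsilon\delta^{\frac np-\frac{n-1}2-\epsilon}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p},\qquad p\ge p_c.
\end{equation}
They also proved, for elliptic $S$ in \cite{BD1} and for all $H_\upsilon$ in \cite{BD3}, that
\begin{equation}\label{bd2}
\|f\|_p\lesssim_\epsilon\delta^{\frac{n+1}{2p}-\frac{n-1}4-\epsilon}\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2},\qquad p\ge p(k):=\frac{2(n+1-k)}{n-1-k}.
\end{equation}
We first show that the $\epsilon$ is unnecessary away from the endpoints.

\begin{theorem}\label{t1}
For every $S$ as above and every $p>p_c$,
$$\|f\|_p\lesssim\delta^{\frac np-\frac{n-1}2}\Big(\sum_{\theta\in\P_\delta}\|f_\theta\|_p^p\Big)^{1/p}.$$
Similarly, \eqref{bd2} holds for $S$ with $\epsilon=0$ whenever $p>p(k)$.
\end{theorem}

At $p=p_c$ some loss is unavoidable. In the elliptic case we find its exact size.

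\begin{theorem}\label{t2}
If $S$ is elliptic and $C^\infty$, then
\begin{equation}\label{weak}
\sup_{\alpha>0}\alpha^{p_c}|\{|f|>\alpha\}|\lesssim\delta^{-1}\sum_{\theta\in\P_\delta}\|f_\theta\|_{p_c}^{p_c}.
\end{equation}
Moreover, $\|f\|_p\lesssim K_p(\delta)(\sum_\theta\|f_\theta\|_p^p)^{1/p}$ with
$$K_p(\delta)=\begin{cases}\delta^{-\frac{n-1}2(\frac12-\frac1p)},&2\le p<p_c,\\ (\delta^{-1}\log\delta^{-1})^{1/p_c},&p=p_c,\\ \delta^{\frac np-\frac{n-1}2},&p>p_c.\end{cases}$$
\end{theorem}

For the elliptic paraboloid all three bounds are attained, up to constants. Random signs give the first and constructive interference at a point gives the third. The logarithm is discussed below.

The closest earlier results concern the parabola. Guth, Maldague and Wang \cite{GMW} reduced the loss at $p=6$ to a power of $\log\delta^{-1}$. Following work of Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and of Li and Yung \cite{LY} in the periodic and $p$-adic settings, Du \cite{Du} recently proved
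$$\alpha^6|\{|f|>\alpha\}|\lesssim\Big(\sum_\theta\|f_\theta\|_\infty^2\Big)^2\sum_\theta\|f_\theta\|_2^2 .$$
Du deduced $l^2$ decoupling with no loss for $p<6$ and with the loss $\log\delta^{-1}$ for $p=6$. For the parabola, then, our contribution is \eqref{weak} and the reduction of the loss in $l^6$ decoupling to $(\log\delta^{-1})^{1/6}$. For $n\ge3$ we know of no earlier lossless decoupling with $2<p<\infty$, and of no logarithmic bound at $p_c$.

Our proofs use \eqref{bdp} and \eqref{bd2} as inputs. They do not improve \eqref{bdp} at $p=p_c$ when $S$ is not elliptic, and they do not give the $l^2$ analogue of Theorem \ref{t2}.
\bigskip

Here is an application to exponential sums. Let $\Phi$ be a real nondegenerate quadratic form on $\R^{n-1}$, with $k$ defined by its graph, and let
$$F(x',x_n)=\sum_{j\in\{1,\dots,N\}^{n-1}}a_je(j\cdot x'+\Phi(j)x_n),\qquad N\ge2.$$
Apply the theorems with $\delta=N^{-2}$ to $\psi(x/N^2)F(x'/N,x_n/N^2)$, where $\psi$ is a band limited Schwartz function. Periodicity in $x'$ gives the following.

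\begin{corollary}\label{cor}
With norms taken over $[0,1]^n$,
\begin{align*}
\|F\|_p&\lesssim N^{n-1-\frac{2n}p}\|a\|_{l^p}&&\text{if }p>p_c,\\
\|F\|_p&\lesssim N^{\frac{n-1}2-\frac{n+1}p}\|a\|_{l^2}&&\text{if }p>p(k),\\
\|F\|_{p_c}&\lesssim(N^2\log N)^{1/p_c}\|a\|_{l^{p_c}}&&\text{if $\Phi$ is definite.}
\end{align*}
\end{corollary}

The second line is the scale invariant Strichartz estimate for any flat torus and any signature. Killip and Vi\c{s}an \cite{KV} proved it for diagonal definite forms by the circle method. See also \cite{LZ} for the symmetric hyperbolic case. With $\|a\|_{l^2}$ in place of $N^{2/p_c}\|a\|_{l^{p_c}}$, the third line is known for the standard form when $n=2$ \cite{DFGGL,LY} and $n=3$ \cite{HK}, and is conjectured in \cite{DFGGL} for all $n$. Corollary \ref{cor} confirms this in every dimension when the $|a_j|$ are all comparable.

Bourgain's example \cite{B} shows that the logarithm is needed. Take $\Phi(j)=\sum\upsilon_ij_i^2$ and $a_j=1$. For odd $r\le N^{1/3}$ and $(b_n,r)=1$, Gauss sums give $|F|\gtrsim(N/\sqrt r)^{n-1}$ on the box $|x'-b'/r|\le c/N$, $|x_n-b_n/r|\le c/N^2$. These boxes are disjoint, so with $\varphi$ denoting Euler's function,
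$$\|F\|_{p_c}^{p_c}\gtrsim N^{n+1}\sum_r\varphi(r)r^{-2}\sim N^2\log N\,\|a\|_{l^{p_c}}^{p_c}.$$
In particular, Theorem \ref{t1} fails at $p=p_c$ for every $H_\upsilon$.

\section{Lossless decouplings above the critical index}

This section contains the proof of Theorem \ref{t1}. We will see that the set where $|f|$ is within a factor $K$ of its trivial bound is sparse. On such a set, $L^2$ orthogonality handles all intermediate scales. Decoupling is then needed only across two ranges of scales, each of ratio $K^{O(1)}$. The use of sparseness is inspired by Tao's $\epsilon$ removal lemma \cite{T} and by the density arguments of Heo, Nazarov and Seeger \cite{HNS}.

We need a framework that is stable under rescaling. Put $d=n-1$. The letters $L,M,N$ will denote powers of two. The surface $S$ is covered by finitely many affine images of graphs over $[0,1]^d$ of functions $\phi_0:\R^d\to\R$ with the following properties: $\phi_0$ is as regular as $S$, and $\phi_0-\sum\upsilon_i\xi_i^2$ is compactly supported with Hessian of norm at most $1$. Fix one of them, and let $\F$ consist of the phases
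$$\phi(\xi)=t^{-2}\big(\phi_0(a+t\xi)-\phi_0(a)-t\nabla\phi_0(a)\cdot\xi\big),\qquad a\in\R^d,\ 0<t\le1.$$
Their Hessians are uniformly equicontinuous and their gradients are uniformly bi-Lipschitz. Let $\Theta_N$ be the partition of $[0,1]^d$ into cubes $\theta=\xi_\theta+[0,1/N]^d$.

\begin{definition}
An $N$-family, with phase $\phi\in\F$ and parameter $A\ge1$, is a collection $(f_\theta)_{\theta\in\Theta_N}$ of Schwartz functions such that $\widehat{f_\theta}$ is supported in
$$\{(\xi,\xi_n):|\xi-\xi_\theta|_\infty\le A/N,\ |\xi_n-\phi(\xi)|\le A/N^2\}.$$
We denote both the family and its sum by $f$. With $\E$ denoting an average, put
$$\|f\|_{p,q,N}=N^{d-\frac{d+2}p}\big(\E_{\theta\in\Theta_N}\|f_\theta\|_p^q\big)^{1/q}.$$
\end{definition}

By approximation, it suffices to prove both theorems for $N$-families with $N\sim\delta^{-1/2}$. For $\epsilon=0$, the right sides of \eqref{bdp} and \eqref{bd2} become $\|f\|_{p,p,N}$ and $\|f\|_{p,2,N}$. Constants may depend on $A$ and $\phi_0$, but will be uniform over $\F$. We write
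$$|x|_\theta=N^{-1}|x'+x_n\nabla\phi(\xi_\theta)|+N^{-2}|x_n|$$
and record five elementary facts.

(a) If $M\le N$, the functions $f_\tau=\sum_{\theta\subset\tau}f_\theta$, $\tau\in\Theta_M$, form an $M$-family. A modulation and the substitution $x\mapsto(M^{-1}(x'+x_n\nabla\phi(\xi_\tau)),M^{-2}x_n)$ turn $(f_\theta)_{\theta\subset\tau}$ into an $N/M$-family and respect the norms $|\cdot|_\theta$. Neither operation changes $A$.

(b) Let $B$ be a power of two with $A\le B\le N$. Sorting the $\theta$ by $N\xi_\theta$ modulo $B$ splits $f$ into $B^d$ parts. After a translation and a shear in frequency, each is an $N/B$-family with parameter $1$.

(c) Let $m_z(\xi,\xi_n)=\chi\big(N(\xi-z),N^2(\xi_n-\phi(z)-\nabla\phi(z)\cdot(\xi-z))\big)$, where the bump $\chi\ge0$ is chosen so that $m_z=1$ on the support of $\widehat{f_\theta}$ for all $z\in\theta$. The operator $\Pi_\theta$ with multiplier $m_{\xi_\theta}$ has kernel $O_E(N^{-d-2}(1+|x|_\theta)^{-E})$ for every $E$, so it is bounded on all $L^p$. For any measurable sets $E_\theta$, the functions $\Pi_\theta(f_\theta1_{E_\theta})$ form an $N$-family with a larger $A$.

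(d) Fix a Schwartz function $\psi$ with Fourier support in the unit ball and $|\psi|\ge1$ on $[-\frac12,\frac12]^n$. For a cube $Q$ with center $x_Q$ and side $\rho$, let $\psi_Q=\psi((\cdot-x_Q)/\rho)$. If $\rho\ge N^2$, then $(\psi_Qf_\theta)$ is an $N$-family with a larger $A$.

(e) For $z$ in a bounded set, the condition $|x'+x_n\nabla\phi(z)|\le t$ defines a set of measure $O((t/|x|)^d)$. Likewise, the number of $\theta$ with $|x|_\theta\le2$ is $O(N^d(1+|x|/N)^{-d})$, and it is zero unless $|x|\lesssim N^2$. Both claims follow from the bi-Lipschitz property.

\begin{theorem}\label{t3}
Let $2\le q\le p_0<p<\infty$. Assume that $\|f\|_{p_0}\lesssim_\epsilon N^\epsilon\|f\|_{p_0,q,N}$ for all families with phase $\sum\upsilon_i\xi_i^2$. Then $\|f\|_p\lesssim\|f\|_{p,q,N}$ for all families with phase in $\F$.
\end{theorem}

By \eqref{bdp} and \eqref{bd2}, we may take $(p_0,q)=(p_c,p_c)$ or $(p(k),2)$. This implies Theorem \ref{t1}, since $\|f\|_{p,p_c,N}\le\|f\|_{p,p,N}$ and the case $p=\infty$ is trivial.

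We assume the hypothesis of Theorem \ref{t3} for the rest of the section. As in \cite[Section 7]{BD1}, it extends to $\F$ in the form
\begin{equation}\label{dec}
\|f\|_{p_0,q,M}\lesssim_\epsilon(N/M)^\epsilon\|f\|_{p_0,q,N},\qquad1\le M\le N.
\end{equation}
Indeed, fix a power of two $B$. If $M\ge M(B)$, each rescaled phase in (a) is within $B^{-2}$ of a quadratic form on the relevant ball, and these forms are uniformly equivalent to the model. Hence $\|f\|_{p_0,q,M}\le C_\epsilon B^{\epsilon/2}\|f\|_{p_0,q,BM}$, with $C_\epsilon$ independent of $B$. Choose $B^{\epsilon/2}\ge C_\epsilon$, iterate, and use the triangle inequality on the $O_\epsilon(1)$ remaining scales. Note that the left side of \eqref{dec} is $\|f\|_{p_0}$ when $M=1$.
\bigskip

The first lemma is a $TT^*$ estimate on finite sets. Stationary phase is unavailable for $C^2$ phases, but one integration by parts will be enough. Let
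$$\kappa_N(x)=\Big(1+\frac{|x|}N\Big)^{-d}\Big(\frac1{1+|x|}+\frac{|x|}{N^2}\Big)^{1/4}\Big(1+\frac{|x|}{N^2}\Big)^{-3}.$$

\begin{lemma}\label{sample}
Let $f$ be an $N$-family, let $X\subset\R^n$ be finite and let $2\le r\le\infty$.

(i) If $L\le N$, $\sigma\in\Theta_L$ and $\Lambda=\max_{x\in X}\sum_{y\in X}\min(1,L^n\kappa_N(x-y))$, then
$$L^d\|f_\sigma\|_{l^r(X)}\lesssim\Lambda^{1/r}N^{d-\frac{d+2}r}\big(\E_{\theta\subset\sigma}\|f_\theta\|_r^2\big)^{1/2}.$$

(ii) If $\phi_0$ is $C^\infty$ and $\Lambda=\max_{x\in X}\sum_{y\in X}(1+|x-y|)^{-d/2}$, then
$$\|f\|_{l^r(X)}\lesssim\Lambda^{1/r}\|f\|_{r,2,N}.$$
\end{lemma}

\begin{proof}
The case $r=\infty$ is trivial. Interpolating the operator $(F_\theta)\mapsto\sum\Pi_\theta F_\theta$, we may assume $r=2$. If $m\ge0$ and $m\ge1$ on the support of $\widehat{f_\sigma}$, then
$$\Big|\sum_{x\in X}a_xf_\sigma(x)\Big|^2\le\|f_\sigma\|_2^2\sum_{x,y\in X}a_x\overline{a_y}\,\check m(x-y).$$
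By Schur's test and orthogonality, (i) follows once we find such an $m$ with
\begin{equation}\label{ker}
|\check m|\lesssim N^{-2}\min(L^{-d},L\kappa_N).
\end{equation}
Take $m=N^d\int b(z)m_z\,dz$, where $1_\sigma\le b\le1_{2\sigma}$ and $|\nabla b|\lesssim L$. With $\Psi(z)=x'\cdot z+x_n\phi(z)$ and $V=\nabla\Psi$,
$$\check m(x)=N^{-2}\int b(z)e(\Psi(z))\check\chi(V(z)/N,x_n/N^2)\,dz.$$
The first bound in \eqref{ker} is clear, and it implies the second if $|x|\le1$. For $|x|>1$, integrate by parts using
$$e(\Psi)=(|x|+|V|^2)^{-1}\big(|x|+(2\pi i)^{-1}V\cdot\nabla\big)e(\Psi).$$
Since $|V|+|DV|\lesssim|x|$ and $|x|/N^2\lesssim|V|/N+|x_n|/N^2$, we get
$$|\check m(x)|\lesssim LN^{-2}\Big(1+\frac{|x|}{N^2}\Big)^{-3}\int_{2\sigma}\frac{|x|}{|x|+|V|^2}\Big(1+\frac{|V|}N\Big)^{-n}dz.$$
The fraction $|x|/(|x|+|V|^2)$ is at most $|x|^{1/4}|V|^{-1/2}$. Decomposing dyadically in $|V|\lesssim|x|$ and using (e), we bound the integral by $O(|x|^{1/4}t^{-1/2}(t/|x|)^d)$ with $t=\min(|x|,N)$. This proves \eqref{ker}.

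For (ii), take $m=b(\xi)b_1(N^2(\xi_n-\phi(\xi)))$ with fixed bumps $b,b_1$. Stationary phase gives $|\check m(x)|\lesssim N^{-2}(1+|x|)^{-d/2}$.
\end{proof}

We now use this to show that large values are sparse.

\begin{lemma}\label{sparse}
There is a constant $C_0\ge n+2$ with the following property. Suppose $K\ge2$, $\|f\|_{\infty,q,N}\le K\alpha$ and $K^{C_0}\le L_0\le N$. If $X\subset\{|f|>\alpha\}$ is $L_0$-separated, then for each ball $B$ of radius $\rho$,
$$\#(X\cap B)\lesssim K^{n+2}(1+\rho/N)^d(1+\rho L_0/N^2).$$
\end{lemma}

\begin{proof}
The set $X$ is finite. Let $u$ be the least number such that $\#(X\cap B)\le u(1+\rho/N)^d$ whenever $\rho\le N^2/L_0$, and fix such a ball. For the set $X\cap B$ and $L=1$, the quantity in Lemma \ref{sample}(i) satisfies
$$\Lambda\lesssim1+u\sum_{L_0\le2^j\lesssim N^2/L_0}(2^{-j}+2^jN^{-2})^{1/4}\lesssim1+uL_0^{-1/4}.$$
Let $T_\theta=B+\{|x|_\theta\le CK\}$ and $g_\theta=\Pi_\theta(f_\theta1_{T_\theta})$. On $B$ we have $|f-g|\lesssim(CK)^{-1}\sum\|f_\theta\|_\infty\le\alpha/C$. Thus $|g|>\alpha/2$ on $X\cap B$ if $C$ is large. Also $|T_\theta|\lesssim K^nN^{d+2}(1+\rho/N)^d$, so
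$$\|g\|_{2,2,N}^2\lesssim K^{n+2}\alpha^2(1+\rho/N)^d.$$
Lemma \ref{sample} now gives $u\lesssim K^{n+2}(1+uL_0^{-1/4})$. For large $C_0$ this forces $u\lesssim K^{n+2}$. A larger ball is covered by $O((\rho L_0/N^2)^n)$ balls of radius $N^2/L_0$, and the lemma follows.
\end{proof}

The main step replaces the loss $N^\epsilon$ with $K^\epsilon$.

\begin{proposition}\label{level}
If $K\ge2$ and $\|f\|_{\infty,q,N}\le K\alpha$, then $U=\{|f|>\alpha\}$ satisfies
$$\alpha^{p_0}|U|\lesssim_\epsilon K^\epsilon\|f\|_{p_0,q,N}^{p_0}.$$
\end{proposition}

\begin{proof}
Fix a large integer $J$, and then $\eta>0$ small in terms of $J$ and $\epsilon$. Let $L_0$ be the least power of four with $L_0\ge K^{C_0}$, and put $L_{j+1}=L_j^{4(n+1)}$. If $N\le L_J^2$, then \eqref{dec} suffices. So assume $N>L_J^2$.

For $x\in U$, let $\nu_j(x)$ count the dyadic $L_0$-cubes that meet $U$ and lie in the dyadic $L_j$-cube containing $x$. After sorting the $L_0$-cubes into $2^n$ separated classes, Lemma \ref{sparse} gives $1=\nu_0\le\dots\le\nu_J\lesssim K^{n+2}$. Hence for some $j<J$,
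\begin{equation}\label{gap}
\nu_{j+1}(x)\le CK^{(n+2)/J}\nu_j(x).
\end{equation}
Fix $j$, and write $L=L_j$, $L'=L_{j+1}$ and $M=N/L'\ge L'$. Let $X$ be the set of centers of the dyadic $L$-cubes containing a point of $U$ that satisfies \eqref{gap}. It suffices to estimate $f$ on the union $U_j$ of these cubes.

By \eqref{gap}, each dyadic $L'$-cube contains $O(K^{(n+2)/J})$ points of $X$. By Lemma \ref{sparse}, a ball of radius $\rho\ge L'$ contains $O(L(1+\rho/N)^d(1+\rho/M^2))$ of them. For $|x|\sim\rho$, the product $\kappa_M(x)(1+\rho/N)^d(1+\rho/M^2)$ is $O(\rho^{-1/4})$ if $\rho\le M$. If $\rho\ge M$, it is
$$\lesssim(M/\rho+1/L')(\rho/M^2)^{1/4}(1+\rho/M^2)^{-2}.$$
These bounds sum to $O((L')^{-1/4})$ over dyadic $\rho\ge L'$. Thus Lemma \ref{sample}(i) applies at scale $M$ to each translate of $X$, with
$$\Lambda\lesssim K^{(n+2)/J}+L^{n+1}(L')^{-1/4}\lesssim K^{(n+2)/J}.$$

Let $Q$ be the $L$-cube centered at $x\in X$. Apply \eqref{dec} and Bernstein's inequality to the $L^{1/2}$-family $\psi_Qf$. Then use the almost orthogonality of the functions $\psi_Qf_\sigma$, $\sigma\in\Theta_L$, and H\"older's inequality. This gives
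\begin{align*}
\|f\|_{L^{p_0}(Q)}&\lesssim_\eta L^\eta\|\psi_Qf\|_{2,q,L^{1/2}}\lesssim L^{\eta+\frac{d-1}2}\big(\E_\sigma\|\psi_Qf_\sigma\|_2^q\big)^{1/q}\\
&\lesssim L^\eta\Big(\E_\sigma\Big(\int|L^df_\sigma(x+Ly)|^{p_0}|\psi(y)|^2dy\Big)^{q/p_0}\Big)^{1/q}.
\end{align*}
Take the $l^{p_0}(X)$ norm and move it inside by Minkowski's inequality. Lemma \ref{sample}(i) for the sets $X+Ly$, followed by \eqref{dec}, yields
$$\|f\|_{L^{p_0}(U_j)}\lesssim_\eta L^\eta\Lambda^{1/p_0}\|f\|_{p_0,q,M}\lesssim_\eta L_J^{2\eta}K^{(n+2)/J}\|f\|_{p_0,q,N}.$$
Since $L_J\le K^{O_J(1)}$, our choice of $J$ and $\eta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $a_\theta=\|f_\theta\|_p$ and normalize $\E a_\theta^q=1$. For $h\in2^{\mathbb Z}$ put
$$E_{\theta,h}=\{ha_\theta<|f_\theta|\le2ha_\theta\},\qquad f^h_\theta=\Pi_\theta(f_\theta1_{E_{\theta,h}}),\qquad\mu_h=\E_\theta\,a_\theta^q|E_{\theta,h}|.$$
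Then $f=\sum_hf^h$, $\sum_hh^p\mu_h\le1$ and $\|f^h\|_\infty\le\|f^h\|_{\infty,q,N}\lesssim hN^d$. Since $q\le p_0$, Jensen's inequality gives
$$\|f^h\|_{p_0,q,N}^{p_0}\lesssim(hN^d)^{p_0}N^{-d-2}\mu_h.$$
Let $\lambda\in2^{\mathbb Z}$. Wherever $|f|>C_\epsilon\lambda N^d$, we have $|f^h|>(\lambda/h)^\epsilon\lambda N^d$ for some $h\ge\lambda$. Proposition \ref{level} with $K\sim(h/\lambda)^{1+\epsilon}$ therefore gives
$$|\{|f|>C_\epsilon\lambda N^d\}|\lesssim_\epsilon N^{-d-2}\sum_{h\ge\lambda}(h/\lambda)^{(1+\epsilon)(p_0+\epsilon)}\mu_h.$$
Choose $\epsilon$ so that $(1+\epsilon)(p_0+\epsilon)<p$. Multiplying by $(\lambda N^d)^p$ and summing over $\lambda$, we obtain $\|f\|_p^p\lesssim N^{dp-d-2}$, as required.
\end{proof}

\section{A weak type decoupling at the critical index}

We turn to Theorem \ref{t2}. From now on $\phi_0$ is smooth and elliptic, and $p=p_c=2+\frac4d$. Thus $dp=2n+2$, and \eqref{dec} with $q=2$ gives
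\begin{equation}\label{l2}
\|f\|_p^p\lesssim_\epsilon N^\epsilon\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{p/2}\le N^\epsilon I(f),\qquad I(f):=N^2\sum_\theta\|f_\theta\|_p^p.
\end{equation}
Our goal is $\|f\|_{p,\infty}^p\lesssim I(f)$. The argument has two stages. In the first we find a power gain over \eqref{l2} for families that resemble neither of its two extremal examples. In the second we use this gain at one fixed scale to bound the weak type constant by a small multiple of itself plus a constant.

During the first stage, $\lessapprox$ means $\lesssim_\epsilon N^\epsilon$ for each $\epsilon>0$. The next lemma is a version of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}, and we adapt their induction. See \cite{CLPY} for another weighted formulation. Indices with $f_\theta=0$ may be omitted.

\begin{lemma}\label{refined}
Let $f$ be an $N$-family and let $v=\sum v_\theta$, where the weights $v_\theta>0$ satisfy $v_\theta(x+y)\le v_\theta(x)(1+|y|_\theta)^n$. Then
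$$\int|f|^pv^{-2/d}\lessapprox\sum_\theta\int|f_\theta|^pv_\theta^{-2/d}.$$
\end{lemma}

\begin{proof}
Let $C(N)$ be the best constant over $\F$, with $A$ fixed. Trivially $C(N)\le N^{dp}$. Choose $M$ with $M^2\le N<4M^2$, and let $v_\tau=\sum_{\theta\subset\tau}v_\theta$ for $\tau\in\Theta_M$. As $|y|_\theta\lesssim|y|/N$, we have $v_\tau(x+y)\lesssim v_\tau(x)(1+|y|/M^2)^n$. On a cube $Q$ of side $M^2$, \eqref{l2} and H\"older's inequality give
$$\int_Q|f|^p\lessapprox\Big(\sum_\tau\|\psi_Qf_\tau\|_p^2\Big)^{p/2}\le v(x_Q)^{2/d}\sum_\tau v_\tau(x_Q)^{-2/d}\|\psi_Qf_\tau\|_p^p.$$
Divide by $v(x_Q)^{2/d}$ and sum over a tiling to get $\int|f|^pv^{-2/d}\lessapprox\sum_\tau\int|f_\tau|^pv_\tau^{-2/d}$. By (a), $C(N)\lessapprox C(N/M)$. Iterate a large fixed number of times and then use the trivial bound.
\end{proof}

Call an $N$-family \emph{bounded} if $\|f_\theta\|_\infty\lesssim N^{-d}$ for all $\theta$. For such a family put
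$$w(f)=N^{-2}\sum_\theta\|f_\theta\|_2^2,\qquad U_K=\{|f|\ge1/K\}.$$
Since $I(f)\lesssim w(f)$, \eqref{l2} implies
\begin{equation}\label{glob}
K^{-p}|U_K|\lessapprox w(f).
\end{equation}
Let $Q$ be a cube of side $\rho\in[1,N^2]$, and let $M^2\le\rho<4M^2$. Then $\psi_Qf$ is a bounded $M$-family. The Fourier supports of the $\psi_Qf_\theta$, $\theta\in\Theta_N$, overlap $O((1+N/\rho)^d)$ times, so this $M$-family satisfies
\begin{equation}\label{wloc}
w(\psi_Qf)\lesssim\rho^{-1}(1+N/\rho)^dN^{-d}\rho^n=(1+\rho/N)^d.
\end{equation}
Applying \eqref{glob} to it, we find
\begin{equation}\label{loc}
K^{-p}|U_K\cap Q|\lessapprox(1+\rho/N)^d.
\end{equation}

Any gain in \eqref{loc} produces a gain in \eqref{glob}. This comes from combining Lemma \ref{refined} with C\'ordoba's $L^2$ argument for tubes. Related weighted $l^p$ decouplings appear in \cite{GW}.

\begin{lemma}\label{gain}
Let $f$ be a bounded $N$-family and let $U\subset U_K$. Assume that $K^{-p}|U\cap Q|\le u(\rho/N)^d$ for all cubes $Q$ of side $\rho\in[N,N^2]$. Then
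$$K^{-p}|U|\lessapprox u^{1/n}w(f).$$
\end{lemma}

\begin{proof}
Let $r=pd/n=2+\frac2n$ and $v_\theta(x)=\sup_z|f_\theta(z)|^{r/2}(1+|x-z|_\theta)^{-n}$. These weights satisfy the hypothesis of Lemma \ref{refined}, and $|f_\theta|^pv_\theta^{-2/d}\le|f_\theta|^r$. From $f_\theta=\Pi_\theta f_\theta$ we get $v_\theta^2\lesssim|f_\theta|^r*N^{-d-2}(1+|\cdot|_\theta)^{-2n}$. Hence $\int v_\theta^2\lesssim\|f_\theta\|_r^r$.

Let $a_\theta=N^{-d-2}1_{\{|x|_\theta\le1\}}$, so that $v_\theta\lesssim v_\theta*a_\theta$. By (e),
$$\sum_\theta a_\theta*a_\theta(x)\lesssim N^{-2}(1+|x|/N)^{-d}1_{|x|\lesssim N^2}.$$
Schur's test gives $\sum_\theta\|G*a_\theta\|_2^2\lessapprox K^puN^{-2}\|G\|_2^2$ for $G$ supported in $U$. By duality,
$$\int_Uv^2\lessapprox K^puN^{-2}\sum_\theta\|f_\theta\|_r^r.$$
H\"older's inequality and Lemma \ref{refined} now give
$$K^{-r}|U|\le\Big(\int|f|^pv^{-2/d}\Big)^{d/n}\Big(\int_Uv^2\Big)^{1/n}\lessapprox(K^puN^{-2})^{1/n}\sum_\theta\|f_\theta\|_r^r.$$
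Finally, $\sum\|f_\theta\|_r^r\lesssim N^{2/n}w(f)$ and $r+p/n=p$.
\end{proof}

Inequality \eqref{glob} can be sharp when $K\sim1$, which means constructive interference. It can also be sharp when $w(f)\gtrsim N^d$, which allows the wave packets to fill a cube of side $N^2$. We show that there are no other possibilities. This fails for the hyperbolic paraboloid in $\R^3$, where the caps along a line give $K\sim N$, $w(f)\sim1$ and $|U_K|\gtrsim N^4$.

\begin{proposition}\label{stab}
For each $0<\beta<1$ there is $c(\beta)>0$ such that the following holds. If $f$ is a bounded $N$-family, $K\ge N^\beta$ and $w(f)\le N^{d-\beta}$, then
$$K^{-p}|U_K|\lesssim_\beta N^{-c(\beta)}w(f).$$
\end{proposition}

\begin{proof}
Let $\mu(r)$ be the supremum of $K^{-p}|U_K\cap Q|(1+\rho/N)^{-d}$ over cubes $Q$ of side $\rho\le r$. By \eqref{loc}, $\mu(N^2)\lessapprox1$. By Lemma \ref{gain}, it suffices to improve this by a power of $N$. Put $\gamma=\beta/(4n)$. The trivial bound $|U_K\cap Q|\le|Q|$ gives $\mu(N^{4\gamma})\le N^{-\beta}$.

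Suppose $Q$ has side $\rho\in[N^{4\gamma},N^{2-2\gamma}]$, and let $M^2\le\rho<4M^2$. Lemma \ref{gain} applies to the $M$-family $\psi_Qf$ and the set $U_K\cap Q$, with
$$u=\sup_{M\le t\le\rho}\mu(t)\Big(\frac Mt+\frac MN\Big)^d\lessapprox\mu(\rho^{3/4})+\rho^{-1/4}+\frac{\rho^{1/2}}N.$$
In view of \eqref{wloc}, we conclude that
$$\mu(r)\lessapprox\big(\mu(r^{3/4})+N^{-\gamma}\big)^{1/n},\qquad r\le N^{2-2\gamma}.$$
After $O_\beta(1)$ iterations this gives $\mu(N^{2-2\gamma})\lesssim_\beta N^{-c}$, with $c>0$ depending on $\beta$. For $\rho>N^{2-2\gamma}$ we use \eqref{glob} instead:
$$K^{-p}|U_K|(1+\rho/N)^{-d}\lessapprox N^{2\gamma d-\beta}\le N^{-\beta/2}.$$
\end{proof}
\bigskip

We begin the second stage by fixing $N_*$. Let $D\ge1$ be the least constant such that $\|f\|_{p,\infty}^p\le DI(f)$ for all $N$-families with $N\le N_*$, phase in $\F$ and parameter $1$. It is finite by the triangle inequality. No implicit constant below depends on $N_*$ or $D$. By (a) and (b), for any fixed $A$,
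\begin{equation}\label{ind}
M^2\sum_{\tau\in\Theta_M}\|f_\tau\|_{p,\infty}^p\lesssim DI(f),\qquad M\le N\le N_*.
\end{equation}
We will prove that for each $A$, each $\epsilon>0$ and each dyadic cube $Q_0$ of side $N^2$,
\begin{equation}\label{goal}
\alpha^p|U|\le(\epsilon D+C_{\epsilon,A})I(f),\qquad U:=\{x\in Q_0:|f(x)|>\alpha\}.
\end{equation}
Applying this to $\psi_{Q_0}f$ and summing over $Q_0$ gives $D\le C(\epsilon D+C_\epsilon)$. Hence $D\lesssim1$, which is \eqref{weak}.

Fix $f$ and $Q_0$, and normalize so that $I:=I(f)=|Q_0|=N^{2n}$. Choose $\omega\sim(1+|x|)^{-2n}$ with Fourier support in the unit ball. For $M\le N$ define
$$g_M=\Big(\sum_{\tau\in\Theta_M}|f_\tau|^2\Big)*M^{-2n}\omega(\cdot/M^2).$$
The next lemma gains a power over the bound for $g_M$ that \eqref{ind} gives directly. Its proof combines the high-low decomposition of \cite{GMW} with the mechanism behind velocity averaging \cite{GLPS}. A weak type bootstrap based on a Littlewood--Paley decomposition of $|f|^2$ also occurs in \cite{DFGGL}.

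\begin{lemma}\label{smooth}
There is $c_0=c_0(n)\in(0,1]$ such that for all $M\le N$ and $t>0$,
$$t^{p/2}|\{x\in Q_0:g_M(x)>t\}|\lesssim(M^{-c_0}D+t^{-c_0})I.$$
\end{lemma}

\begin{proof}
As $|Q_0|=I$, we may assume that $t$ is large. Put $s=p/2>1$ and $G=\sum_\tau|f_\tau|^2$. Let $S_\lambda$ be a smooth frequency cutoff equal to $1$ on $|\zeta|\le\lambda$ and supported in $|\zeta|\le2\lambda$, and let $\Delta_\lambda=S_\lambda-S_{\lambda/2}$. For dyadic $Y\ge1$,
$$g_M=S_{Y/N^2}\,g_M+\sum_{Y/N^2<\lambda\le M^{-2}}\Delta_\lambda g_M,$$
where $\lambda$ is dyadic and the sum may be empty.

Expand $G$ into products $f_\theta\overline{f_{\theta'}}$. For each $\theta$, only $O(Y^d)$ of these survive $S_{Y/N^2}$. Also $\|\sum|f_\theta|^2\|_s^s\le I=N^{2n}$. Young's inequality therefore gives $\|S_{Y/N^2}\,g_M\|_\infty\lesssim Y^{2n}$. Choose $Y\sim t^{1/(2n)}$ so that this norm is at most $t/2$.

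Now fix $\lambda$ in the sum. Put $M'=\min(N,1/\lambda)\ge M$ and $b_\lambda=1/(\lambda M'^2)\ge1/M'$. Then $\Delta_\lambda G=\Delta_\lambda\sum_{\sigma\in\Theta_{M'}}F_\sigma$, where $F_\sigma$ is the sum of $f_\sigma\overline{f_{\sigma'}}$ over the $O(1)$ cubes $\sigma'$ that lie in the same $\tau$ as $\sigma$ and within $O(1/M')$ of it. The Fourier support of $F_\sigma$ lies in the slab
$$|\zeta_n-\nabla\phi(\xi_\sigma)\cdot\zeta'|\lesssim M'^{-2}.$$
Let $R_\sigma$ be a smooth frequency cutoff to this slab. It is convolution with a measure of mass $O(1)$.

A frequency with $|\zeta|\sim\lambda$ belongs to a proportion $O(b_\lambda)$ of the slabs. Indeed, if $b_\lambda$ is small, membership forces $|\zeta'|\sim\lambda$. It then confines the points $\nabla\phi(\xi_\sigma)$, which are bounded and $\gtrsim1/M'$ separated, to a strip of width $O(b_\lambda)$. Thus the operator $(H_\sigma)\mapsto\Delta_\lambda\E_\sigma R_\sigma H_\sigma$ has norm $O(b_\lambda^{1/2})$ from $L^2(\Theta_{M'}\times\R^n)$ to $L^2(\R^n)$, where $\Theta_{M'}$ carries the uniform probability measure. Its norms on $L^1$ and $L^\infty$ are $O(1)$. By Riesz--Thorin followed by real interpolation, its norm on $L^{s,\infty}$ is $O(b_\lambda^c)$ for some $c=c(n)>0$. Since $d(s-1)=2$,
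$$\|\Delta_\lambda g_M\|_{s,\infty}\lesssim b_\lambda^c\Big(M'^2\sum_\sigma\|f_\sigma\|_{p,\infty}^p\Big)^{1/s}.$$
If $\lambda>1/N$, this is $O(\lambda^c(DI)^{1/s})$ by \eqref{ind}. If $\lambda\le1/N$, then $M'=N$ and it is $O((\lambda N^2)^{-c}I^{1/s})$. The space $L^{s,\infty}$ is normable, so the whole sum has norm $O((M^{-c}D^{1/s}+Y^{-c})I^{1/s})$. The lemma follows.
\end{proof}

This already gives \eqref{goal} for separated sets. The proof is a stopping time version of the Hal\'asz--Montgomery method for large values.

\begin{proposition}\label{sep}
Assume $M_0\le N$ and $M_0^d\le\alpha^2$. If $X\subset U$ has at most one point in each dyadic cube of side $M_0^2$, then
$$\alpha^p\#X\lesssim(1+M_0^{-c_0/2}D)I.$$
\end{proposition}

\begin{proof}
Let $M_1$ be the largest power of two with $M_1\le N$ and $M_1^d\le\alpha^2$. For $M_0\le M\le M_1$ put
$$e_M=M^{-c_0/8}+(M/M_1)^{c_0/8},$$
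so that $\sum_Me_M\lesssim1$. Start with $X_{M_0}=X$. For $M=2M_0,\dots,M_1$, obtain $X_M$ from $X_{M/2}$ by emptying every dyadic $M^2$-cube that contains more than $e_MM^d$ of its points. Then for $M_0\le M'\le M$, each dyadic $M'^2$-cube contains at most $e_{M'}M'^d$ points of $X_M$.

Suppose $Q$ is emptied at step $M$. The bounds from the earlier steps show that $X_{M/2}\cap Q$ has $\sim e_MM^d$ points. They also show that this set satisfies $\Lambda\lesssim1+\sum e_{M'}\lesssim1$ in Lemma \ref{sample}(ii). Applying that lemma to the $M$-family $\psi_Qf$, we get
$$\alpha^2e_MM^d\lesssim M^{-2}\sum_{\tau\in\Theta_M}\|\psi_Qf_\tau\|_2^2\lesssim M^{2d}g_M(x),\qquad x\in Q.$$
Thus $g_M>t_M$ on $Q$, where $t_M\sim e_M\alpha^2M^{-d}\gtrsim(M_1/M)^{1/2}$. Since $|Q|=M^{2d+2}$, Lemma \ref{smooth} gives
\begin{align*}
\alpha^p\#(X_{M/2}\setminus X_M)&\lesssim e_M^{-2/d}\,t_M^{p/2}\,|\{x\in Q_0:g_M(x)>t_M\}|\\
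&\lesssim\big(M^{-c_0/2}D+(M/M_1)^{c_0/4}\big)I.
\end{align*}
Here we used $e_M^{-2/d}\le\min(M,M_1/M)^{c_0/4}$. The sum over $M$ is acceptable.

It remains to count $X_{M_1}$. If $M_1<N$, then $\alpha^2\sim M_1^d$, and
$$\#X_{M_1}\le2M_1^{-d-2}|Q_0|\lesssim\alpha^{-p}I.$$
If $M_1=N$, then $\Lambda\lesssim1$ for the whole set $X_{M_1}$. Lemma \ref{sample}(ii) with $r=p$ gives $\alpha^p\#X_{M_1}\lesssim\|f\|_{p,2,N}^p\le I$.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Put $\beta=c_0/(8p)$ and let $L$ be a large power of four, to be chosen in terms of $\epsilon$ and $A$. If $N\le L$ or $\alpha\le L^n$, then trivially $\alpha^p|U|\le C_LI$. Assume neither holds. From here on, $\lessapprox$ hides a factor $C_\eta L^\eta$ with $\eta>0$ arbitrary.

We split the functions $f_\tau$, $\tau\in\Theta_L$, by size. Let $h_0=\alpha L^{\beta-d}$, and let $h$ run over the $O(\log L)$ numbers $2^jh_0\le\alpha$ with $j\ge0$. Put
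$$f^-_\tau=\Pi_\tau(f_\tau1_{|f_\tau|\le h_0}),\qquad f^h_\tau=\Pi_\tau(f_\tau1_{h<|f_\tau|\le2h}),\qquad f^+=f-f^--\sum_hf^h.$$
At each point of $U$, one of $|f^-|$, $|f^h|$, $|f^+|$ exceeds $\alpha'=\alpha/(C\log L)$. Call the corresponding subsets $U^-$, $U^h$ and $U^+$.

The family $f^+$ only involves values $|f_\tau|>\alpha$. By orthogonality and \eqref{ind},
$$\alpha^p|U^+|\lessapprox\alpha^{p-2}\sum_\tau\int_{|f_\tau|>\alpha}|f_\tau|^2\lesssim\sum_\tau\|f_\tau\|_{p,\infty}^p\lesssim L^{-2}DI.$$

The $L$-family $f^-/(h_0L^d)$ is bounded. By \eqref{loc} with $K=h_0L^d/\alpha'$, each $L$-cube meets $U^-$ in a set of measure $\lessapprox L^{\beta p}$. Choose one point of $U^-$ in each dyadic $L$-cube that meets it. Proposition \ref{sep} with $M_0=L^{1/2}$ gives
$$\alpha^p|U^-|\lessapprox L^{\beta p}(1+L^{-c_0/4}D)I=(L^{c_0/8}+L^{-c_0/8}D)I.$$

Finally, fix $h$ and put $K=hL^d/\alpha'\ge L^\beta$. For each dyadic cube $Q\subset Q_0$ of side $L^2$, the $L$-family $F^Q=\psi_Qf^h/(hL^d)$ is bounded, and $|F^Q|\ge1/K$ on $U^h\cap Q$. The kernel bound in (c) shows that
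\begin{equation}\label{wq}
w(F^Q)\lesssim\min\big(L^d,h^{-2}g_L(x)\big),\qquad x\in Q.
\end{equation}
Moreover, \eqref{ind} gives
$$\sum_Qw(F^Q)\lesssim L^{-2n}\sum_\tau|\{|f_\tau|>h\}|\lesssim(hL^d)^{-p}DI.$$
Note that $\alpha^p\lessapprox(hL^d)^pK^{-p}$. By Proposition \ref{stab}, the cubes with $w(F^Q)\le L^{d-\beta}$ therefore contribute $\lessapprox L^{-c(\beta)}DI$ to $\alpha^p|U^h|$.

On each remaining cube, \eqref{wq} forces $g_L>t$, where $t\sim h^2L^{d-\beta}\ge\alpha^2L^{-d}\ge L$. For such a cube, \eqref{glob} and \eqref{wq} give
$$\alpha^p|U^h\cap Q|\lessapprox(hL^d)^pL^d\sim L^{\beta p/2}t^{p/2}|Q|.$$
By Lemma \ref{smooth}, these cubes contribute $\lessapprox L^{\beta p/2-c_0}DI$ in total.

Adding the estimates, we obtain $\alpha^p|U|\le(CL^{-c}D+C_L)I$, where $c>0$ and $C$ are independent of $L$. Taking $L$ large proves \eqref{goal}, and with it \eqref{weak}.
\end{proof}

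It remains to deduce the bounds $K_p(\delta)$ in Theorem \ref{t2}. Above the critical index they are contained in Theorem \ref{t1}. Below it, apply Marcinkiewicz interpolation to $(F_\theta)\mapsto\sum\Pi_\theta F_\theta$, using $L^2$ orthogonality and \eqref{weak}.

At the critical index, normalize $I(f)=|Q_0|$ as before. Bernstein's inequality gives $\|f\|_\infty\lesssim N^{O(1)}$. Summing \eqref{weak} over the dyadic levels $1\le\alpha\lesssim N^{O(1)}$, we get
$$\int_{Q_0}|f|^{p_c}\lesssim|Q_0|+I(f)\log(2N)\lesssim I(f)\log(2N).$$
The resulting inequality is homogeneous, so we may apply it to $\psi_{Q_0}f$ and sum over $Q_0$. This completes the proof of Theorem \ref{t2}.

\end{document}
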